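\documentclass[centertags,12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}

\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cX{\mathcal X}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\bQ{\bar{\mathbb Q}}
\def\P{\mathbf P}
\def\bh{\mathbf h}
\def\fu{\mathfrak u}
\def\fn{\mathfrak n}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Ceresa cycles of Fermat quotient curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a power of a prime $p\ge 7$. We prove that a Fermat quotient curve of degree $N$ is either hyperelliptic or has a Ceresa cycle of infinite order modulo algebraic equivalence.
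\end{abstract}

\maketitle

\section{Introduction}

Let $a,b,c$ be non-zero residues modulo $N$ with $a+b+c=0$ and $\gcd(a,b,c,N)=1$. The Fermat quotient curve $\cC=\cC^N_{a,b,c}$ is the non-singular projective model of
$$
w^N=t^a(1-t)^b .
$$
It is the quotient of the Fermat curve of degree $N$ by a cyclic group of order $N$. Let $g$ be its genus and $J$ its Jacobian. Once a base point is chosen, the $k$-th symmetric power of $\cC$ maps onto a subvariety $W_k$ of $J$, and the Ceresa cycles
$$
\Xi_k:=W_k-(-1)_*W_k,\qquad 1\le k\le g-2,
$$
are homologically trivial. Their classes modulo algebraic equivalence (over $\bQ$ or, equivalently, over $\mathbb C$) do not depend on the base point.

These classes vanish for hyperelliptic curves, and do not vanish for a very general curve \cite{ceresa}. The first explicit non-vanishing example was the Fermat quartic \cite{harris}, \cite{bloch}, and since then the problem has often been studied for Fermat curves and their quotients. Modulo algebraic equivalence, many of these curves have been treated one at a time, see \cite{kimura}, \cite{otsubo}, \cite{tad1}, \cite{tad2}. Infinite families of Fermat curves and of Fermat quotients appear in \cite{em} and \cite{nemoto}, but the results there concern rational equivalence. Non-vanishing passes from a curve to its covers. It does not pass to quotients: the curve $\cC^9_{1,2,6}$ is not hyperelliptic, and yet its Ceresa cycle is torsion modulo algebraic equivalence \cite{bs}; see also \cite{ls}. We show that no such curve exists when $N$ is a power of a prime $p\ge7$.

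\begin{theorem}\label{t1}
Let $N$ be a power of a prime $p\ge 7$, and let $\cC=\cC^N_{a,b,c}$. Exactly one of the following cases occurs.
\begin{itemize}
\item[I)] Two of $a,b,c$ coincide, and $\cC$ is hyperelliptic.
\item[II)] The residues $a,b,c$ are pairwise distinct, and $\Xi_k$ has infinite order modulo algebraic equivalence for every $1\le k\le g-2$.
\end{itemize}
\end{theorem}

Our method does not apply to the primes $2,3,5$, and we do not obtain a classification for arbitrary $N$. For general degrees, and for non-cyclic coverings, it gives the following.

\begin{theorem}\label{t2}
The Ceresa cycle $\Xi_1$ has infinite order modulo algebraic equivalence for each of the following curves.
\begin{itemize}
\item[i)] $\cC^N_{a,b,c}$, provided that $a,b,c$ are non-zero and pairwise distinct modulo some divisor $p^n$ of $N$, with $p\ge7$ prime.
\item[ii)] Any non-hyperelliptic curve of positive genus which is a Galois covering of $\P^1$, branched over three points, whose group is a $p$-group with $p\ge 7$.
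\end{itemize}
\end{theorem}

The $p$-adic Abel--Jacobi class of $\Xi_1$ splits into components under the complex multiplication of $J$, and we prove non-vanishing component by component, see Corollary \ref{nonzero}. For prime degree this yields a number of independent cycles which is quadratic in the genus.

\begin{theorem}\label{t3}
Let $N=p\ge7$ be prime, let $a,b,c$ be pairwise distinct, and take the base point over $t=0$. Let $\Gamma$ be the group generated by the cycles $\alpha_*\Xi_1$ with $\alpha\in\Z[\zeta_p]\subseteq{\rm End}(J)$. All of them are defined over $\Q(\zeta_p)$.
\begin{itemize}
\item[i)] Modulo rational equivalence, $\Gamma$ has rank at least $(p-1)(p-5)/6$.
\item[ii)] Modulo algebraic equivalence, $\Gamma$ has rank at least $(p-1)(p-11)/24$.
\end{itemize}
\end{theorem}

Ihara \cite{ihara86} showed that the Galois action on the Tate modules of all Fermat quotients of $p$-power degree is governed by power series in two variables. We use the same point of view for Ceresa classes. If a component of the class vanishes, then a certain triangular representation of degree three of the fundamental group of $\P^1\setminus\{0,1,\infty\}$ is Galois invariant (Section \ref{triangular}). Testing the invariance against two Galois elements gives a power series, which must vanish at the point corresponding to the curve. The degenerate and the hyperelliptic quotients account for seven factors of this series, and a computation in degree seven shows that the remaining factor is a unit (Section \ref{series}). The existence of the two Galois elements for every $p\ge7$ rests on two known cases of Vandiver's conjecture, one of which comes from the computer-assisted theorem $K_8(\Z)=0$ of \cite{dekm}.

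\section{Preliminary results on the fundamental group of $\P^1\setminus\{0,1,\infty\}$}\label{prel}

From now on $p\ge7$ is a prime and $G:=\Gal(\bQ/\Q(\mu_{p^\infty}))$. Let $F$ be the pro-$p$ fundamental group of $\P^1_{\bQ}\setminus\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$. It is free on the standard loops $x,y$ around $0$ and $1$. We put $z:=(xy)^{-1}$.

Let $F=F(1)\supset F(2)\supset\cdots$ be the lower central series. The associated graded Lie algebra is free over $\Z_p$ on the classes $X,Y$ of $x,y$. Put $Z:=-X-Y$ and $U:=[X,Y]$. In this Lie algebra juxtaposition stands for the adjoint action, so that $XYU=[X,[Y,U]]$. Note that $XYU=YXU$. Modulo the second derived ideal, an element of degree $m\ge2$ is uniquely of the form $P(X,Y)U$, where $P$ is a commutative form of degree $m-2$.

The next two results are due to Ihara, apart from the formula in Result \ref{R2}, which is due to Anderson, Coleman and Ihara--Kaneko--Yukinari. See \cite{ihara90} for an account, and also \cite{ihara86}, \cite{iky}.

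\begin{result}\label{R1}
For $\sigma\in G$ there are $f_\sigma,g_\sigma\in F(2)$ such that
$$
\sigma(x)=x,\qquad \sigma(y)=f_\sigma^{-1}yf_\sigma,\qquad \sigma(z)=g_\sigma^{-1}zg_\sigma .
$$
If $f_\sigma\in F(m)$, then its class $\psi(X,Y)$ in $F(m)/F(m+1)$ satisfies
\begin{equation}\label{rel}
\psi(X,Y)+\psi(Y,X)=0,\qquad [Y,\psi(X,Y)]+[Z,\psi(X,Z)]=0 .
\end{equation}
\end{result}

For odd $m\ge3$, let $\chi_m:G\to\Z_p$ be the Soul\'e character. Its reduction modulo $p$ is the Kummer character of
$$
\eta_m:=\prod_{i=1}^{p-1}(\zeta_p^i-1)^{i^{m-1}} .
$$

\begin{result}\label{R2}
Let $m\ge3$ be odd and $f_\sigma\in F(m)$. Let $P$ be the form attached to the class of $f_\sigma$. Then the coefficient of $X^{m-2}$ in $P$ is
$$
\pm\frac{\chi_m(\sigma)}{(p^{m-1}-1)(m-1)!}\,.
$$
\end{result}

For a $\Z_p[\Gal(\Q(\zeta_p)/\Q)]$-module, the $i$-th eigenspace is the one on which the group acts by the $i$-th power of the Teichm\"uller character.

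\begin{result}\label{R3}
Let $A$ be the $p$-part of the class group of $\Q(\zeta_p)$.
\begin{itemize}
\item[1)] The $(p-m)$-th eigenspace of $A$ is trivial for $m=3$ {\rm\cite{kurihara}} and for $m=5$ {\rm\cite{dekm}}.
\item[2)] {\rm(Mazur--Wiles; see \cite[Chapter 15]{wash})} For even $i$ with $2\le i\le p-3$, the $i$-th eigenspace of $A$ has the same order as the $i$-th eigenspace of the $p$-part of the group of units modulo cyclotomic units.
\end{itemize}
\end{result}

We need the solutions of (\ref{rel}) in low degree. They are well known, but we derive them in the shape used later. Put $Q:=X^2+XY+Y^2$ and
\begin{equation}\label{psi}
\psi_3:=(X+Y)U,\qquad \psi_5:=2(X+Y)QU+[U,(Y-X)U].
\end{equation}

\begin{lemma}\label{lie}
Over $\Q_p$, the equations {\rm(\ref{rel})} have no non-zero solution of degree $2$ or $4$. For $m=3,5$, every solution of degree $m$ is a multiple of $\psi_m$.
\end{lemma}

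\begin{proof}
Modulo the second derived ideal, (\ref{rel}) reads $P(X,Y)=P(Y,X)$ and $YP(X,Y)=ZP(X,Z)$. Hence $XYP(X,Y)$ is symmetric in $X,Y,Z$, and so it is $XYZ$ times a symmetric form of degree $m-3$. It follows that $P=0$ for $m=2,4$, while $P$ is a multiple of $Z$ for $m=3$ and of $ZQ$ for $m=5$.

The second derived ideal starts in degree $5$, where it is spanned by $[U,XU]$ and $[U,YU]$. This settles $m\le4$. For $m=5$, the first equation leaves only
$$
\psi=-\alpha\, ZQU+\beta\,[U,(Y-X)U].
$$
We have $2QU=(X^2+Y^2+Z^2)U$, $[Y,Z]=U$ and $[X,Z]=-U$. Therefore $\psi(X,Z)=\alpha YQU+\beta[U,(Z-X)U]$, and
$$
[Y,\psi(X,Y)]+[Z,\psi(X,Z)]=(2\beta-\alpha)[U,QU].
$$
Since $[U,QU]\neq0$, we get $\alpha=2\beta$.
\end{proof}

\begin{proposition}\label{sigma}
For $m=3,5$ there is $\sigma_m\in G$ such that $f_{\sigma_m}$ lies in $F(m)$ and its class in $F(m)/F(m+1)$ is $\psi_m$ times a unit of $\Z_p$.
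\end{proposition}

\begin{proof}
We first show that $(\chi_3,\chi_5):G\to\Z_p^2$ is onto, by the argument of \cite{is}. Modulo $p$-th powers in $\Q(\zeta_p)^*$, the element $\eta_m$ generates the $(p-m)$-th eigenspace of the cyclotomic units, and $2\le p-m\le p-3$. By Result \ref{R3}, $\eta_m$ is not a $p$-th power. The classes of $\zeta_p,\eta_3,\eta_5$ lie in three different eigenspaces, so they are independent. The only classes which become trivial in $\Q(\mu_{p^\infty})$ are the powers of $\zeta_p$. Hence $\chi_3$ and $\chi_5$ are independent modulo $p$, and the surjectivity follows.

Choose $\sigma_3$ and $\sigma_5$ with images $(1,0)$ and $(0,1)$. By Lemma \ref{lie}, every $f_\sigma$ lies in $F(3)$. By Result \ref{R2}, its class is a unit times $\chi_3(\sigma)\psi_3$. This proves the assertion for $\sigma_3$, and it shows that $f_{\sigma_5}\in F(4)$. Using Lemma \ref{lie} again, $f_{\sigma_5}\in F(5)$, and Result \ref{R2} with $m=5$ gives the assertion for $\sigma_5$.
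\end{proof}

\section{Preliminary results on Fermat quotients and their Ceresa cycles}\label{curves}

In Sections \ref{curves}--\ref{hodge} we assume $N=p^n$. At least two of $a,b,c$ are then units. The curve does not change if $a,b,c$ are permuted or multiplied by a common unit, so we take $a=1$. The base point is the unique point $o$ over $t=0$.

Put $\zeta:=e^{2\pi i/N}$, $K:=\Q(\zeta)$ and $E:=\Q_p(\zeta)$. Let $H$ be the first \'etale homology group of $\cC_{\bQ}$ with coefficients in $E$. By comparison, $H=H_1(\cC(\mathbb C),K)\otimes_KE$. For $j\in\Z/N$, let $H_j$ be the subspace on which the covering transformation defined by the loop $x$ acts as $\zeta^j$. It comes from a subspace of $H_1(\cC(\mathbb C),K)$, and it is stable under $\Gal(\bQ/K)$.

Write $B_1(\tau):=\tau-\lfloor\tau\rfloor-\frac12$. For a unit $h$ modulo $N$, put
$$
\varepsilon(h):=2\big(B_1(ha/N)+B_1(hb/N)+B_1(hc/N)\big).
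$$
This is an odd function with values $\pm1$. The following is classical, see \cite{kr}.

\begin{result}\label{R4}
The space $H_j$ is a line if $ja,jb,jc$ are all non-zero, and is zero otherwise. The intersection form pairs $H_j$ with $H_{-j}$. The line dual to $H_j$ has Hodge type $(1,0)$ or $(0,1)$, and the types for $j$ and $-j$ are opposite. Two units $h,h'$ give the same type if and only if $\varepsilon(h)=\varepsilon(h')$.
\end{result}

In particular, the homology class $\omega\in\wedge^2H(-1)$ of $\cC$ in $J$ is a sum of $g$ non-zero terms, one in each line $(H_j\wedge H_{-j})(-1)$.

A homologically trivial $k$-cycle $\Xi$ on $J$, defined over a finite extension $K'$ of $K$, has a $p$-adic Abel--Jacobi class
$$
\nu(\Xi)\in H^1\big(K',\wedge^{2k+1}H(-k)\big).
$$
This class depends only on the rational equivalence class of $\Xi$, and it is compatible with correspondences. As the coefficients have characteristic zero, restriction to a finite extension of $K'$ is injective. For the Pontryagin product with an arbitrary cycle $W$, compatibility gives
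\begin{equation}\label{pont}
\nu(\Xi*W)=\nu(\Xi)\wedge[W].
\end{equation}
For a set $I$ of $2k+1$ indices $j$ with $H_j\ne0$, let $\nu_I(\Xi)$ be the component of $\nu(\Xi)$ along the line $\bigwedge_{j\in I}H_j$. The Hodge type of $I$ is the sum of the types of its elements. The next lemma is the argument of Harris \cite{harris} and Bloch \cite{bloch}.

\begin{lemma}\label{level}
If $I$ has type $(k+2,k-1)$ or $(k-1,k+2)$, then $\nu_I(\Xi)=0$ for every $\Xi$ which is torsion modulo algebraic equivalence.
\end{lemma}

\begin{proof}
Over a finite extension, a non-zero multiple of $\Xi$ equals $\gamma_*D$. Here $D$ is a divisor of degree zero on a non-singular projective curve $\cD$, and $\gamma$ is a $(k+1)$-cycle on $\cD\times J$. Let $\varphi\in H^{2k+1}(J(\mathbb C),K)$ be the coordinate function along $\bigwedge_{j\in I}H_j$. Then $\gamma^*\varphi\in H^1(\cD(\mathbb C),K)$ has type $(2,-1)$ or $(-1,2)$, so it is zero. Thus $\varphi\circ\gamma_*=0$ on homology, and the $I$-component of $\nu(\gamma_*D)=\gamma_*\nu(D)$ vanishes.
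\end{proof}

We call a triple $\bh=(h_1,h_2,h_3)$ of integers, or of residues modulo $N$, {\em admissible} if $h_1+h_2+h_3=0$ and the $h_i$ are non-zero and pairwise distinct modulo $p$. No two of the $h_i$ are then opposite. We write $\nu_\bh$ for the component of $\nu(\Xi_1)$ along $H_{h_1}\wedge H_{h_2}\wedge H_{h_3}$.

\begin{lemma}\label{hyper}
If two of $a,b,c$ coincide, then $\cC$ is hyperelliptic and $\nu_\bh=0$ for every admissible $\bh$.
\end{lemma}

\begin{proof}
The two equal residues are units, so $\cC$ is isomorphic to the hyperelliptic curve $w^N=t(1-t)$. If the base point is a Weierstrass point, then $\Xi_1=0$. A change of base point translates $W_1$. By (\ref{pont}), it alters $\nu(\Xi_1)$ by a class with coefficients in $H\wedge\omega$. Such a class has no $\bh$-component, because no two of the $h_i$ are opposite.
\end{proof}

Let $\Pi$ be the pro-$p$ fundamental group of $(\cC_{\bQ},o)$. Let $\fu$ be the Lie algebra over $E$ of its largest nilpotent quotient of class two. There is an exact sequence of Galois modules
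\begin{equation}\label{ext}
0\longrightarrow L\longrightarrow\fu\longrightarrow H\longrightarrow0,\qquad L:=\wedge^2H/\langle\omega\rangle ,
\end{equation}
and the bracket of $\fu$ is induced by the exterior product. Define $\iota:\wedge^3H(-1)\to\Hom(H,L)$, by means of the intersection form, as
$$
\iota(e_1\wedge e_2\wedge e_3)(e):=\langle e,e_1\rangle\, e_2\wedge e_3+\langle e,e_2\rangle\, e_3\wedge e_1+\langle e,e_3\rangle\, e_1\wedge e_2 .
$$
The following theorem of Hain and Matsumoto \cite{hm} is the Galois counterpart of a theorem of Harris and Pulte \cite{pulte}; see also \cite{blls}. It holds for every pointed curve of genus at least $3$ over a number field.

\begin{result}\label{R5}
The class of the extension {\rm(\ref{ext})} in $H^1(K,\Hom(H,L))$ is a non-zero rational multiple of $\iota_*\nu(\Xi_1)$.
\end{result}

\section{Triangular representations arising from a vanishing component}\label{triangular}

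Fix an admissible triple $\bh$ of integers, and put $s:=h_1+h_2=-h_3$. We consider representations $\rho$ of $F$ of the form
\begin{equation}\label{rho}
\rho(x)=\begin{pmatrix}u^{s}&0&0\\0&u^{h_2}&0\\0&0&1\end{pmatrix},\qquad
\rho(y)=\begin{pmatrix}v^{s}&n_1&n_3\\0&v^{h_2}&n_2\\0&0&1\end{pmatrix}.
\end{equation}

\begin{proposition}\label{invariant}
Assume that $\nu_\bh=0$ for the curve $\cC^N_{1,b,c}$. Then there is a continuous representation $\rho:F\to\GL_3(E)$ of the form {\rm(\ref{rho})}, with $u=\zeta$, $v=\zeta^b$ and $n_1n_2\ne0$, such that $\rho\circ\sigma$ is conjugate to $\rho$ by a diagonal matrix for every $\sigma\in G$.
\end{proposition}

\begin{proof}
The covering $\cC\to\P^1$ corresponds to the homomorphism $F\to\Z/N$ with $x\mapsto1$ and $y\mapsto b$. The group $\Pi$ is the quotient of its kernel by the inertia groups, one of which is generated by $x^N$. Thus $F$ maps onto $\Pi\rtimes\langle x\rangle$, where $x$ has order $N$. The expansion $w=t^{1/N}(1-t)^{b/N}$ has rational coefficients and lifts $\overrightarrow{01}$ to a tangential base point at $o$. Hence the action of $G$ on $F$ induces the usual action on $\Pi$. It commutes with conjugation by $x$, since $\sigma(x)=x$. So the eigenspaces $\fu_j$ and $L_j$ of $x$ are stable under $G$.

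Put $L':=H_{h_1}\wedge H_{h_2}$. As $s\neq0$ modulo $N$, the coordinate projection $\wedge^2H\to L'$ kills $\omega$. It induces an equivariant projection $L\to L'$, which vanishes on $L_j$ for $j\ne s$. Push out the sequence $0\to L_s\to\fu_s\to H_s\to0$ along this projection. We obtain an extension of $H_s$ by $L'$.

Only the line $H_{h_1}\wedge H_{h_2}\wedge H_{h_3}$ contributes to the $\Hom(H_s,L')$-component of $\iota$. By Result \ref{R5} and our assumption, the extension therefore splits. In other words, the projection $L_s\to L'$ extends to a $G$-equivariant linear map $\fu_s\to L'$.

Let $\fn:=H_{h_1}\oplus H_{h_2}\oplus L'$ be the Heisenberg Lie algebra with centre $L'$ and bracket given by the exterior product. The residues $h_1,h_2,s$ are distinct. We may thus define a linear map $\pi:\fu\to\fn$ by taking the natural maps $\fu_{h_i}\to H_{h_i}$ for $i=1,2$, the above map $\fu_s\to L'$, and zero on the other eigenspaces. On $L$ it is the projection to $L'$, so it is a homomorphism of Lie algebras. It commutes with $G$ and with $x$.

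Identify $\fn$ with the strictly upper triangular matrices, placing $H_{h_1}$, $H_{h_2}$ and $L'$ in the positions $(1,2)$, $(2,3)$ and $(1,3)$. Then $x$ acts on $\fn$ as conjugation by $\diag(\zeta^s,\zeta^{h_2},1)$. Together with this matrix, $\exp\circ\,\pi\circ\log$ defines a representation of $\Pi\rtimes\langle x\rangle$, and hence a representation $\rho$ of $F$. It has the form (\ref{rho}), because $yx^{-b}$ maps into $\Pi$. If $n_1$ were zero, the $(1,2)$-entry would vanish on all of $\rho(F)$, against the surjectivity of $\pi$. Likewise $n_2\neq0$.

Finally, let $\sigma\in G$ act on $H_{h_i}$ by the scalar $\lambda_i$. Then it acts on $\fn$ as conjugation by $\diag(\lambda_1\lambda_2,\lambda_2,1)$. This matrix commutes with $\rho(x)$, so it conjugates $\rho$ into $\rho\circ\sigma$.
\end{proof}

\section{The power series associated to $\sigma_3$ and $\sigma_5$}\label{series}

We keep the triple $\bh$ of integers fixed and let the curve vary. Put
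$$
\Lambda:=\Z_p[[S,T]],\qquad u:=1+S,\qquad v:=1+T .
$$
Regard $n_1,n_2,n_3$ as indeterminates. Then (\ref{rho}) defines a continuous representation $\rho$ of $F$ over $\Lambda[[n_1,n_2,n_3]]$. For every element of $\rho(F)$, the entries in the positions $(1,2)$, $(2,3)$ and $(1,3)$ lie in $\Lambda n_1$, $\Lambda n_2$ and $\Lambda n_3+\Lambda n_1n_2$, respectively. In particular the $n_i$ can be given arbitrary values in $E$, and the representation in Proposition \ref{invariant} is a specialization of $\rho$.

For $m_0,\ldots,m_3\in\Lambda$, write
$$
[m_1,m_2,m_3;m_0]:=\begin{pmatrix}0&m_1n_1&m_3n_3+m_0n_1n_2\\0&0&m_2n_2\\0&0&0\end{pmatrix}.
$$
For $\sigma\in G$, define $A_1,A_2,A_3,B(\sigma),M(\sigma)\in\Lambda$ by
$$
\rho(\sigma(y))=\diag(v^s,v^{h_2},1)+[A_1,A_2,A_3;B(\sigma)],\qquad M(\sigma):=A_3-A_1A_2 .
$$
With $\sigma_3,\sigma_5$ as in Proposition \ref{sigma}, let
$$
\Omega:=M(\sigma_3)B(\sigma_5)-M(\sigma_5)B(\sigma_3)\in\Lambda .
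$$

\begin{lemma}\label{zero}
If $\nu_\bh=0$ for the curve $\cC^N_{1,b,c}$, then $\Omega$ vanishes at $(u,v)=(\zeta,\zeta^b)$.
\end{lemma}

\begin{proof}
Specialize to the representation in Proposition \ref{invariant}. Conjugation by a diagonal matrix multiplies $n_1,n_2,n_3$ by scalars $\lambda_1,\lambda_2,\lambda_1\lambda_2$. Since $n_1n_2\ne0$, we get $\lambda_i=A_i$ for $i=1,2$. Comparing the $(1,3)$-entries gives
$$
M(\sigma)n_3+B(\sigma)n_1n_2=0\qquad\text{for all }\sigma\in G .
$$
For $\sigma=\sigma_3,\sigma_5$ this is a homogeneous linear system with the non-zero solution $(n_3,n_1n_2)$. Its determinant is the value of $\Omega$.
\end{proof}

\begin{lemma}\label{divisible}
The series $\Omega$ is divisible in $\Lambda$ by
$$
\Delta:=(u-1)^2(v-1)(uv-1)(v-u)(u^2v-1)(uv^2-1).
$$
\end{lemma}

\begin{proof}
The six distinct factors of $\Delta$ are pairwise non-associate primes of the factorial ring $\Lambda$, so they can be treated separately.

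If $u=1$, then $\rho(x)=1$ and $\rho(F)$ is abelian. Hence $\rho(f_\sigma)=1$. So $u-1$ divides both $M(\sigma)$ and $B(\sigma)$, and $(u-1)^2$ divides $\Omega$.

To compute $A_i$ we may put $n_j=0$ for $j\neq i$. The unipotent elements of $\rho(F)$ then commute with each other, and they include $\rho(f_\sigma)$ and $\rho(g_\sigma)$. If $v=1$, then $\rho(y)$ is unipotent, whence $\rho(\sigma(y))=\rho(y)$. If $uv=1$, then $\rho(z)$ is unipotent, whence $\rho(\sigma(z))=\rho(z)$; as $\sigma(x)=x$, again $\rho(\sigma(y))=\rho(y)$. In both cases $A_1=A_2=A_3=1$. Therefore $v-1$ and $uv-1$ divide $M(\sigma)$ for all $\sigma$, and they divide $\Omega$.

The last three factors are associates of $v-u^\beta$, where $\beta=1,-2,-\frac12\in\Z_p$. For any $n\ge1$ and $b\equiv\beta\pmod{p^n}$, two of the residues $1,b,-1-b$ coincide. By Lemmas \ref{hyper} and \ref{zero}, the image of $\Omega$ in $\Lambda/(v-u^\beta)=\Z_p[[S]]$ vanishes at $u=\zeta_{p^n}$ for every $n$. By the Weierstrass preparation theorem this image is zero.
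\end{proof}

\begin{lemma}\label{leading}
Modulo $(S,T)^8$, and up to a unit of $\Z_p$, the series $\Omega$ is equal to
$$
S^2T(S+T)(T-S)(2S+T)(S+2T).
$$
\end{lemma}

\begin{proof}
Let $\mathfrak a:=(S,T,n_1,n_2,n_3)$ and $D:=\diag(s,h_2,0)$. In this proof $X$ and $Y$ denote the linear parts of $\rho(x)-1$ and $\rho(y)-1$, namely
$$
X=SD,\qquad Y=TD+[1,1,1;0].
$$
If $f\in F(m)$ has class $\psi$, the Magnus expansion gives $\rho(f)\equiv1+\psi(X,Y)$ modulo $\mathfrak a^{m+1}$. Hence
$$
\rho(f^{-1}yf)-\rho(y)\equiv[Y,\psi(X,Y)]\pmod{\mathfrak a^{m+2}} .
$$
Suppose that $[Y,\psi_m]=[m_1,m_2,m_3;m_0]$. Up to the unit in Proposition \ref{sigma}, we then have
\begin{equation}\label{MB}
\begin{aligned}
M(\sigma_m)&\equiv M_m:=m_3-m_1-m_2 &&\pmod{(S,T)^{m+1}},\\
B(\sigma_m)&\equiv B_m:=m_0&&\pmod{(S,T)^{m}} .
\end{aligned}
\end{equation}
The brackets are computed by the rules
\begin{align*}
\big[X,[m_1,m_2,m_3;m_0]\big]&=S\,[h_1m_1,h_2m_2,sm_3;sm_0],\\
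\big[Y,[m_1,m_2,m_3;m_0]\big]&=T\,[h_1m_1,h_2m_2,sm_3;sm_0]+[0,0,0;m_2-m_1],\\
\big[[m_1,m_2,m_3;m_0],[m_1',m_2',m_3';m_0']\big]&=[0,0,0;m_1m_2'-m_1'm_2].
\end{align*}
Put $r:=h_1h_2$, $\delta:=h_2-h_1$ and $q:=S^2+ST+T^2$, so that
$$
h_2^2-h_1^2=s\delta,\qquad h_2^3-h_1^3=(s^2-r)\delta,\qquad h_2^4-h_1^4=s(s^2-2r)\delta .
$$
Abbreviate $[Ph_1^i,Ph_2^i,Ps^i;m_0]$ to $\{P;m_0\}_i$. We find successively
\begin{align*}
U&=\{S;0\}_1,\qquad XU=\{S^2;0\}_2,\qquad YU=\{ST;S\delta\}_2,\\
[Y,\psi_3]&=\{ST(S+T);\ s\delta S(S+2T)\}_3,\\
QU&=\{Sq;\ s\delta S(S+2T)\}_3,\\
(X+Y)QU&=\{S(S+T)q;\ \delta S\big(s^2(S+T)(S+2T)+(s^2-r)q\big)\}_4,\\
[U,(Y-X)U]&=[0,0,0;\ r\delta S^2(T-S)],\\
[Y,\psi_5]&=\{2ST(S+T)q;\ s\delta S\,\Theta\}_5,
\end{align*}
where
$$
\Theta=2s^2(S+2T)\big(q+T(S+T)\big)+r\big(ST(T-S)-2q(2S+3T)\big).
$$
Now $s^3-h_1^3-h_2^3=3rs$ and $s^5-h_1^5-h_2^5=5rs(s^2-r)$. Thus
\begin{align*}
M_3&=3rs\,ST(S+T),& B_3&=s\delta S(S+2T),\\
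M_5&=10rs(s^2-r)\,ST(S+T)q,& B_5&=s\delta S\,\Theta .
\end{align*}
By (\ref{MB}), $\Omega$ is congruent modulo $(S,T)^8$ to a unit multiple of
$$
M_3B_5-M_5B_3=rs^2\delta\,S^2T(S+T)\big(3\Theta-10(s^2-r)q(S+2T)\big).
$$
In the last bracket the coefficient of $s^2$ is
$$
(S+2T)\big(6T(S+T)-4q\big)=2(T-S)(2S+T)(S+2T),
$$
and the coefficient of $r$ is
$$
(T-S)(3ST+2q)=(T-S)(2S+T)(S+2T).
$$
So $M_3B_5-M_5B_3$ is the polynomial in the statement multiplied by
$$
rs^2\delta(2s^2+r)=h_1h_2h_3^2(h_2-h_1)(h_1-h_3)(h_2-h_3).
$$
This integer is prime to $p$, since $\bh$ is admissible.
\end{proof}

\begin{theorem}\label{product}
The series $\Omega$ is equal to $\Delta$ times a unit of $\Lambda$.
\end{theorem}

\begin{proof}
By Lemma \ref{divisible}, $\Omega=\Delta\Omega'$ with $\Omega'\in\Lambda$. The initial form of $\Delta$ is the polynomial of degree $7$ in Lemma \ref{leading}. Hence the constant term of $\Omega'$ is a unit of $\Z_p$.
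\end{proof}

\begin{corollary}\label{nonzero}
If $a,b,c$ are pairwise distinct modulo $N$, then $\nu_\bh\ne0$ for every admissible triple $\bh$.
\end{corollary}

\begin{proof}
An admissible triple of residues lifts to an admissible triple of integers. Recall that $a=1$ and $c=-1-b$. At $(u,v)=(\zeta,\zeta^b)$ the value of $\Delta$ is
$$
(\zeta-1)^2(\zeta^b-1)(\zeta^{-c}-1)(\zeta^b-\zeta)(\zeta^{1-c}-1)(\zeta^{b-c}-1)\neq0 .
$$
Now apply Theorem \ref{product} and Lemma \ref{zero}.
\end{proof}

\section{Components of Hodge type $(3,0)$}\label{hodge}

We call an admissible triple {\em pure} if $\varepsilon(h_1)=\varepsilon(h_2)=\varepsilon(h_3)$. By Result \ref{R4}, these are the admissible triples of type $(3,0)$ or $(0,3)$. For $i\in\mathbb F_p^*$, let $e_i$ be the mean value of $\varepsilon(h)$ over the residues $h$ modulo $N$ with $h\equiv i\pmod p$. Then $e_{-i}=-e_i$ and $|e_i|\le1$. Put
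$$
R:=\sum_{i\in\mathbb F_p^*}e_ie_{2i}.
$$

\begin{lemma}\label{count}
Modulo $N=p^n$ there are $p^{2n-2}(p-1)(p-5)/6$ unordered admissible triples. The number of pure ones is
$$
p^{2n-2}\big((p-1)(p-5)+6R\big)/24 .
$$
\end{lemma}

\begin{proof}
An ordered admissible triple is determined by a pair of units $h_1,h_2$ such that $h_2/h_1$ avoids the four residues $1,-1,-2,-\frac12$ modulo $p$. This gives the first number. The sum of $\varepsilon(h_1)\varepsilon(h_2)$ over these pairs is
$$
p^{2n-2}\Big(\Big(\sum_ie_i\Big)^2-\sum_ie_i\big(e_i+e_{-i}+e_{-2i}+e_{-i/2}\big)\Big)=2p^{2n-2}R .
$$
The indicator function of the pure triples is
$$
\tfrac14\big(1+\varepsilon(h_1)\varepsilon(h_2)+\varepsilon(h_2)\varepsilon(h_3)+\varepsilon(h_3)\varepsilon(h_1)\big).
$$
Admissibility is a symmetric condition, so the three products have the same sum. Dividing by $6$ gives the second number.
\end{proof}

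\begin{proposition}\label{pure}
If $a,b,c$ are pairwise distinct modulo $N$, then a pure triple exists.
\end{proposition}

\begin{proof}
Since $R\ge-(p-1)$, Lemma \ref{count} settles $p\ge13$.

Let $n=1$. Up to order and a common factor, $(a,b,c)$ is $(1,2,4)$ for $p=7$ and $(1,2,8)$ for $p=11$. In the first case $\bh=(1,2,4)$ is pure. In the second case $\varepsilon(1)=\varepsilon(2)$, so $R>-10$ and Lemma \ref{count} applies.

Let $n\ge2$, and let $d=p^jd'$ with $j\le n-1$ and $p\nmid d'$. By the distribution relation for $B_1$, the mean value of $B_1(hd/N)$ over $h\equiv i\pmod p$ is $B_1(id'/p)/p^{n-1-j}$. We have $2|B_1(id'/p)|\le1-2/p$, and at least two of $a,b,c$ are units. Hence
$$
|e_i|\le\Big(1-\frac2p\Big)\Big(1+\frac2{p^{n-1}}\Big)<1 .
$$
For $p=11$ this gives $R>-10$. For $p=7$ we have $R=2(e_1e_2+e_2e_4+e_4e_1)$, and so
$$
12+6R=6(1+e_1)(1+e_2)(1+e_4)+6(1-e_1)(1-e_2)(1-e_4)>0 .
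$$
In both cases the number in Lemma \ref{count} is positive.
\end{proof}

\section{Cycles of infinite order modulo algebraic equivalence}

\begin{proof}[Proof of Theorem \ref{t1}]
Case I) is contained in Lemma \ref{hyper}. Let $a,b,c$ be pairwise distinct, and choose a pure triple $\bh$ by Proposition \ref{pure}. Write $W_1^-:=(-1)_*W_1$. Since $k!\,W_k$ is the $k$-th Pontryagin power of $W_1$, we have
$$
k!\,\Xi_k=\Xi_1*\sum_{i=0}^{k-1}W_1^{*i}*(W_1^-)^{*(k-1-i)} .
$$
Both $W_1$ and $W_1^-$ have homology class $\omega$. So (\ref{pont}) gives
$$
(k-1)!\,\nu(\Xi_k)=\nu(\Xi_1)\wedge\omega^{k-1}.
$$
Apart from $\pm h_1,\pm h_2,\pm h_3$, there are $g-3$ pairs $\pm j$ with $H_j\neq0$. As $k\le g-2$, we can adjoin $k-1$ of them to $\{h_1,h_2,h_3\}$. The resulting set $I$ has type $(k+2,k-1)$ or $(k-1,k+2)$.

The adjoined pairs are the only pairs of opposite indices in $I$. Therefore $\nu_I(\Xi_k)$ is the exterior product of $\nu_\bh$ with the corresponding $k-1$ terms of $\omega$. Taking this product is an isomorphism between one-dimensional Galois modules. By Corollary \ref{nonzero}, $\nu_I(\Xi_k)\ne0$, and Lemma \ref{level} shows that $\Xi_k$ is not torsion modulo algebraic equivalence.
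\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\cX\to\cC$ be a covering of degree $d$, with compatible base points. The induced homomorphism of Jacobians maps the cycle $\Xi_1$ of $\cX$ to $d$ times that of $\cC$. So it suffices to find a quotient curve which falls under case II) of Theorem \ref{t1}.

In i), the map $(t,w)\mapsto(t,w^{N/p^n})$ is a covering of $\cC^{p^n}_{a,b,c}$. In ii), if the group is cyclic, then the curve is itself a non-hyperelliptic Fermat quotient of $p$-power degree. Otherwise its Frattini quotient is $(\Z/p)^2$, with the images of $x$ and $y$ as a basis. The curve then covers $\cC^p_{1,2,-3}$, and $1,2,-3$ are non-zero and pairwise distinct modulo $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
An element $\alpha\in\Z[\zeta]$ acts on $H_j$ by its conjugate $\alpha^{(j)}$ under $\zeta\mapsto\zeta^j$. Hence the $\bh$-component of $\nu(\alpha_*\Xi_1)$ is
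$$
\alpha^{(h_1)}\alpha^{(h_2)}\alpha^{(h_3)}\,\nu_\bh .
$$
The $p-1$ linear forms $\alpha\mapsto\alpha^{(j)}$ are independent over $E$, and different unordered triples give different monomials in them. These monomials are therefore linearly independent functions on the lattice $\Z[\zeta]$.

Let $\mathcal T$ be any set of unordered admissible triples. By Corollary \ref{nonzero}, the image of $\Gamma$ under the components indexed by $\mathcal T$ spans an $E$-vector space of dimension $|\mathcal T|$. So this image has rank at least $|\mathcal T|$.

For i), take all admissible triples and use Lemma \ref{count}. For ii), take the pure triples. By Lemma \ref{level} their components factor through algebraic equivalence. By Lemma \ref{count} and the inequality $R\ge-(p-1)$, there are at least $(p-1)(p-11)/24$ of them.
\end{proof}

\end{document}
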